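\documentclass[10pt,reqno]{amsart}

\usepackage{amssymb,amsmath,amsthm}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{conjecture}[lemma]{Conjecture}

\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\MF}{MF}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CP}{\mathbb{CP}^2}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^2}
\newcommand{\cO}{\mathcal{O}}
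\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\RG}{R\Gamma}

\begin{document}
\parindent0em
\setlength\parskip{.1cm}

\title[The Rasmussen invariant in homotopy $4$-balls]{On the Rasmussen invariant in homotopy $4$-balls and definite $4$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Rasmussen invariant over $\Q$ bounds the genus of surfaces in every smooth homotopy $4$-ball. In particular, it cannot detect an exotic $4$-sphere in the way proposed by Freedman, Gompf, Morrison and Walker. More generally, it satisfies the adjunction inequality in every closed, simply connected, definite $4$-manifold. The proof deforms the Lee complex along a family of hyperelliptic curves and uses their compactified Jacobians.
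\end{abstract}

\maketitle

\section{Introduction}

The Rasmussen invariant \cite{Ras} satisfies $|s(K)|\leq 2g(\Sigma)$ for every connected oriented surface $\Sigma$ in the standard $4$-ball with boundary the knot $K$. The corresponding bound from knot Floer homology \cite{OS} remains true in any homotopy $4$-ball, but Rasmussen's argument uses link diagrams and only makes sense in $S^3\times[0,1]$. Freedman, Gompf, Morrison and Walker \cite{FGMW} proposed to exploit this difference: a knot with $s(K)\neq0$ that is slice in a homotopy $4$-ball would disprove the smooth $4$-dimensional Poincar\'e conjecture. Manolescu and Piccirillo \cite{MP} turned the proposal into a search among knots with the same $0$-surgery, and extended it to definite manifolds. A much larger search was made in \cite{DG}.

Some special cases have been ruled out. Manolescu, Marengon, Sarkar and Willis \cite{MMSW} proved an adjunction inequality for null-homologous surfaces in the standard $\#^r\CPb$, and deduced that the strategy fails for Gluck twists. Ren \cite{Ren} extended their inequality to all homology classes, and Nakamura \cite{Nak} excluded the family of examples from \cite{MP}. An argument for all homotopy balls in \cite{KM} rested on an identification of $s$ with an instanton invariant which was later retracted, and the general question is listed as open in \cite{Man}. We answer it here. All manifolds and surfaces are smooth, compact and oriented, and $s=s^\Q$ is the original invariant.

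\begin{theorem}\label{thm:ball}
Let $V$ be a contractible $4$-manifold with boundary $S^3$, and $\Sigma\subset V$ a connected, properly embedded surface with boundary a knot $K$. Then
\[
|s(K)|\leq 2g(\Sigma).
\]
In particular, $s(K)=0$ if $K$ is slice in a homotopy $4$-ball.
\end{theorem}

No assumption is made on the handle decompositions of $V$. The theorem is the case $r=0$ of the following adjunction inequality.

\begin{theorem}\label{thm:main}
Let $X$ be a closed, simply connected $4$-manifold with negative definite intersection form, and $\Sigma\subset X\setminus\mathring B^4$ a connected, properly embedded surface with boundary a knot $K$. Let $d_1,\ldots,d_r$ be the coordinates of $[\Sigma]$ in a basis of $H_2(X)$ which diagonalizes the form. Then
\[
s(K)\leq 2g(\Sigma)+\sum_{i=1}^r\big(d_i^2-|d_i|\big).
\]
\end{theorem}

Such a basis exists by Donaldson's theorem \cite{Don}. The bound is the one that holds in the standard manifold by \cite{Ren}, so it cannot distinguish an exotic $\#^r\CPb$ either. On the other hand, obstructions to sliceness which come from $s$ now apply in all homotopy balls. For example, Piccirillo's theorem \cite{Pic} can be strengthened as follows.

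\begin{corollary}\label{cor:conway}
The Conway knot is not slice in any homotopy $4$-ball.
\end{corollary}

In terms of Sch\"utz's integral invariant $s^\Z$ \cite{Sch}, Theorem \ref{thm:ball} controls the first entry. Our proof needs characteristic $0$, and we do not obtain the corresponding statement for the other entries.

Let us describe the proof. After connected sums with $\CP\#\CPb$ the manifold becomes standard, and $\Sigma$ gives a cobordism from $K$ to a union of torus links $T(n,\pm n)$. The Lee complex of $T(n,n)$ has a linear functional of the right degree, but that of $T(n,-n)$ does not. We therefore replace Lee's equation $x^2=t$ \cite{Lee} by a hyperelliptic curve $x^2=t(y)$ of large genus $g$. The deformed complex of $T(n,-n)$ has a suitable functional, which comes from the group $H^g(J,\Theta^{-1})$ of the compactified Jacobian. This functional is torsion, so Lee's generators do not show that it pulls back non-trivially. To show this, we add to $\Sigma$ many parallel copies of the spheres introduced by the connected sums. Lee's generators then determine the pull-back after multiplication by a product of dots, and a calculation at a nodal curve allows us to cancel that product.

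The deformation is built on the description of Khovanov homology by Cautis and Kamnitzer \cite{CK1,CK4}. The parameters attached to link components are those of Batson and Seed \cite{BS}, see also \cite{GH}. The relation between full twists and line bundles on flag Hilbert schemes is due to Gorsky, Negu\c t and Rasmussen \cite{GNR} and to Oblomkov and Rozansky, who also obtain link homologies from the equations of certain plane curves \cite{OR}. We expect the case of a linear polynomial $t(y)$ to be the theory studied by Ballinger \cite{Bal}. The reduction to torus links follows \cite{MMSW}.

Section \ref{sec:def} constructs the deformed complex, and Section \ref{sec:torus} computes it for torus links. Section \ref{sec:node} contains the cancellation result. Theorem \ref{thm:main} is proved in Section \ref{sec:proof}, and the last section derives its consequences.

\section{A deformation of the Lee complex}\label{sec:def}

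Fix $g\geq1$ and a finite set of \emph{colours} $c$. Let
\[
R=\C[t_0,\ldots,t_{2g+1},y_c],\qquad t(y)=\sum_j t_jy^j,\qquad L_0=R[x,y]/(x^2-t(y)).
\]
Then $L_0$ is free over $R[y]$ with basis $1,x$. We give $x$ weight $\xi$, the variables $y$ and $y_c$ weight $\eta$, and $t_j$ weight $2\xi-j\eta$, where $\xi$ and $\eta$ are independent symbols. All sheaves are graded by weights, and $\langle w\rangle$ raises weights by $w$. The \emph{degree} of an element of weight $w$ in cohomological degree $i$ is
\[
w+i(\xi+\eta)/2.
\]
The constructions below commute with derived base change to other regular rings. We use this to set variables equal to each other or to constants.

\subsection{Flags of lattices}
For a sequence of colours $\mathbf c=(c_1,\ldots,c_n)$ write $y_i=y_{c_i}$. Let $F_{\mathbf c}$ be the $R$-scheme of flags of $R[y]$-modules
\[
L_0\supset L_1\supset\cdots\supset L_n
\]
such that $\cE_i=L_{i-1}/L_i$ is a line bundle on which $y$ acts by $y_i$. It is an iterated $\PP^1$-bundle. We also write $\cE_i$ for the functor of tensoring with $\cE_i$.

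If $c_i=c_{i+1}$, the map $y-y_i\colon\cE_i\to\cE_{i+1}$ vanishes on the divisor $X_i=\{L_{i+1}=(y-y_i)L_{i-1}\}$. This divisor is a $\PP^1$-bundle over $F_{\mathbf c'}$, where $\mathbf c'$ omits $c_i$ and $c_{i+1}$. Put $\cF_i=\cE_i\langle-\xi/2-(2i-3)\eta/4\rangle$. On $X_i$ the bundle $\cF_i\otimes\cF_{i+1}$ is trivial, the relative canonical bundle is $\cF_i^{-2}\langle\eta/2\rangle$, and the normal bundle is $\cF_i^{-2}\langle-\eta/2\rangle$. The sheaf $\cF_i^{-1}$ on $X_i$ is the kernel of two functors
\[
\cup_i\colon D^b(F_{\mathbf c'})\to D^b(F_{\mathbf c}),\qquad \cap_i\colon D^b(F_{\mathbf c})\to D^b(F_{\mathbf c'}).
\]
For arbitrary colours let $T_i\colon D^b(F_{\mathbf c})\to D^b(F_{s_i\mathbf c})$ have as kernel the structure sheaf of $\Gamma_i=\{L_j=L'_j\text{ for }j\neq i\}$, where $s_i$ exchanges $c_i$ and $c_{i+1}$. Up to conventions the next lemma is in \cite{CK1,CK4}. We include a proof to fix the shifts.

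\begin{lemma}\label{lm:kernels}
\begin{enumerate}
\item The functor $T_i$ is invertible, and $\cE_{i+1}\cong T_i^{-1}\cE_iT_i^{-1}\langle\eta\rangle$.
\item Up to shift, $\cap_i$ is left and right adjoint to $\cup_i$. The adjunction maps between $\id$ and $\cap_i\cup_i$ have degree $-\xi/2$, and those between $\id$ and $\cup_i\cap_i$ have degree $\xi/2$. If $c_i=c_{i+1}$, the unit fits into an exact triangle
\[
T_i\longrightarrow\id\longrightarrow\cup_i\cap_i\langle\eta/2\rangle[1].
\]
\item Assigning $\cup_i$, $\cap_i$ and $T_i^{\pm1}$ to cups, caps and crossings gives an invariant of coloured tangles, up to isomorphism and shift. In each elementary isotopy the kernels on both sides are shifts of sheaves.
\end{enumerate}
\end{lemma}

\begin{proof}
The action of $y$ on $L_0/L_n$ gives a smooth map from the Quot scheme of $L_0$ to $\mathfrak{gl}_n/GL_n$. The schemes $F_{\mathbf c}$ and $\Gamma_i$ are pulled back from the Grothendieck--Springer resolution and its simple reflection correspondence, which are flat over the space of eigenvalues. By \cite{Ric,BR} the $T_i$ are therefore invertible and satisfy the braid relations, the kernels of reduced words are sheaves, and $T_i^{-1}\cong\cE_i^{-1}T_i\,\cE_{i+1}\langle-\eta\rangle$. This gives (1).

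By Grothendieck duality the left and right adjoints of $\cup_i$ are $\cap_i\langle\eta/2\rangle[1]$ and $\cap_i\langle-\eta/2\rangle[-1]$, which gives the degrees in (2). For equal colours $\Gamma_i$ is the union of the diagonal $\Delta$ and $X_i\times_{F_{\mathbf c'}}X_i$, so there is an exact sequence of kernels
\[
0\to\cup_i\cap_i\langle\eta/2\rangle\to\cO_{\Gamma_i}\to\cO_\Delta\to0.
\]
It does not split over any point of $\Spec R$, and by adjunction its class lies in $\End(\cup_i)=R$. So this class is a non-zero constant times the unit.

We check the remaining relations in (3). Distant pieces commute by base change. The divisors $X_i$ and $X_{i+1}$ meet transversely in a copy of $F_{\mathbf c'}$ on which $\cF_i\otimes\cF_{i+1}$ is trivial, so $\cap_{i\pm1}\cup_i\cong\id$. The kernel of $\cap_i\cup_i$ has cohomology $\cO_\Delta$ in cohomological degrees $\pm1$, so (2) and the triangle identity show that $T_i\cup_i$ is a shift of $\cup_i$.

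Finally we compare $T_1^{\pm1}\cup_2$ with $T_2^{\mp1}\cup_1$, leaving out the strands which are not involved. Let $L_0\supset L'$ be the source flag and $c$ the colour of the cup. Both kernels are line bundles on the subscheme $\{L_3=(y-y_c)L'\}$. For the upper signs they are
\[
(L'/L_2)^{-1}\quad\text{and}\quad(L_0/L')\otimes(L_0/L_1)^{-1}\otimes(L_1/L_2)^{-1},
\]
which are isomorphic. For the lower signs both are $(L_0/L_1)^{-1}$. The relations with caps follow by taking adjoints.
\end{proof}

\subsection{The potential}
In a horizontal slice of a link diagram every colour occurs an even number of times, so $\prod(y-y_i)=p(y)^2$ with $p$ monic. Let $U_{\mathbf c}\subset F_{\mathbf c}$ be the open set where $L_n$ is spanned by the columns of a matrix $A(y)=y^{n/2}\cdot\id+\,$(lower powers of $y$). This matrix is unique. Regard $x$ as an endomorphism of $L_0$, expand at $y=\infty$, and define
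\[
W=\text{coefficient of $y^{-1}$ in }\tr(xA)/p.
\]
This is a function on $U_{\mathbf c}$ of weight $\xi+\eta$. It vanishes on the projective subscheme $\Lambda_{\mathbf c}=\{L_n=pL_0\}$.

Let $\MF_{\mathbf c}$ be the category of matrix factorizations of $W$ with support in $\Lambda_{\mathbf c}$. We use the description in \cite[\S3]{Pre}: take coherent complexes with this support on the derived zero locus of $W$, and invert the natural operator $\beta$ of cohomological degree $2$. Note that $\beta$ has degree $0$. This construction is functorial for kernels on derived fibre products over $\A^1_R$, formed with the maps $W$, and for maps of such kernels.

The correspondences $X_i$ and $\Gamma_i$ preserve $A/p$. So our kernels are sheaves on these fibre products, and the exact sequence and the adjunctions above make sense there. Push-forward from the fibre product over $\A^1_R$ to the product over $R$ is compatible with composition, exact, conservative, and fully faithful on sheaves. The isomorphisms of Lemma \ref{lm:kernels}(3) therefore lift, and the whole lemma holds for the categories $\MF_{\mathbf c}$.

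For the empty sequence we get the perfect complexes over $R[\beta^{\pm1}]$. A coloured link diagram $D$ thus determines such a complex $C(D)$, and disjoint unions go to tensor products. Maps between these complexes are homogeneous, of either parity, and taken up to homotopy. For oriented $D$ we normalize $C(D)$ by using $T_i\langle-\xi/2\rangle$ for a positive braid generator on parallel strands, $T_i\langle(\xi-\eta)/2\rangle$ on antiparallel strands, and the inverses for negative generators.

A movie of a link cobordism, with a colour on each component, induces a map of complexes: births, deaths and saddles are sent to the adjunction maps. We will not need to know whether this map is independent of the movie.

\begin{lemma}\label{lm:crit}
The relative critical scheme of $W$ meets $\Lambda_{\mathbf c}$ in the scheme of flags with $xL_i\subset L_i$ for all $i$.
\end{lemma}

\begin{proof}
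The relative tangent space is spanned by the deformations which apply $1+\epsilon h$ to $L_i,\ldots,L_n$, where $h\in\End_{R[y]}(L_{i-1})$ and $\epsilon^2=0$. At a point of $\Lambda_{\mathbf c}$ such a deformation changes $A/p$ by $\epsilon$ times the polar part of $h$. So $dW$ takes it to the coefficient of $y^{-1}$ in $\tr(xh)$. These coefficients all vanish if and only if all $\tr(xh)$ are polynomials. As $\End_{R[y]}(L_{i-1})$ is self-dual for the trace form, this means $xL_{i-1}\subset L_{i-1}$. The argument works for points with values in any ring.
\end{proof}

We will use the following standard consequence of the Koszul resolution. Let $\Lambda\subset\Lambda_{\mathbf c}$ be smooth over $R$, and suppose that $dW$ is a regular section of its conormal bundle, with zero scheme $Z$. Then the sheaf of endomorphisms of $\cO_\Lambda$ in $\MF_{\mathbf c}$ has cohomology
\begin{equation}\label{eq:koszul}
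\mathcal H^\ast\,\mathcal End(\cO_\Lambda)=\cO_Z[\beta^{\pm1}].
\end{equation}
For $\Lambda=\PP^1$ this shows that the unknot $O$ of colour $c$ has homology $R[x]/(x^2-t(y_c))$, with $1$ in degree $-\xi/2$. Here and below we omit $\beta$ when describing homology. We write $\varepsilon$ for the map which caps off $O$.

\subsection{Orientations and dots}

\begin{definition}
A closed point of $\Spec R$ is \emph{split} if $t(y_c)\neq0$ for all colours $c$.
\end{definition}

Over a split point the flags in Lemma \ref{lm:crit} are reduced points. They correspond to the sequences $\mathbf q=(q_1,\ldots,q_n)$ of points of the curve $x^2=t(y)$ with $y(q_i)=y_i$ whose sum is the divisor of $p$. Write $\bar q$ for the image of $q$ under $x\mapsto-x$.

\begin{lemma}\label{lm:split}
Over a split point, $\MF_{\mathbf c}$ is up to direct summands a sum of categories $\MF_{\mathbf q}$, each equivalent to $\Z/2$-graded vector spaces. The functor $\cup_i$ is the sum of two equivalences, which insert $(q,\bar q)$ and $(\bar q,q)$ into $\mathbf q$. The functor $T_i$ exchanges $q_i$ and $q_{i+1}$.
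\end{lemma}

\begin{proof}
If $y_i\neq y_{i+1}$, then $\Gamma_i$ is the graph of an isomorphism which exchanges $q_i$ and $q_{i+1}$. Starting from a point and using these isomorphisms and the correspondences $X_i$, we find a smooth subvariety $\Lambda\subset\Lambda_{\mathbf c}$ of dimension $n/2$ through any given $\mathbf q$. The Hessian of $W$ vanishes on $T_{\mathbf q}\Lambda$, and it pairs this space perfectly with the normal space because $dW|_\Lambda$ has a reduced zero. So the critical point is non-degenerate, and Kn\"orrer periodicity \cite{Kno} gives the first claim.

By (\ref{eq:koszul}), $\cO_\Lambda$ gives the simple object of $\MF_{\mathbf q}$. A cup takes it to a line bundle on a subvariety of the same kind, which proves the second claim. If $y_i=y_{i+1}$ we use the triangle of Lemma \ref{lm:kernels}. For $q_{i+1}=q_i$ the functor $\cap_i$ vanishes, so $T_i\cong\id$. For $q_{i+1}=\bar q_i$ the unit is an isomorphism onto one summand of $\cup_i\cap_i$, and $T_i$ is the other summand.
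\end{proof}

If $L_1$ is an ideal, then $1$ generates $L_0/L_1$. So the open set where $1$ generates $\cE_1$ contains the critical points in $\Lambda_{\mathbf c}$, and restriction to it is fully faithful on $\MF_{\mathbf c}$. Hence $\cE_1\cong\id$. The function $x_1$ defined on this open set by $x\equiv x_1\bmod L_1$ gives an endomorphism of the identity functor. We define the \emph{dots} $x_i$ inductively by $x_{i+1}=T_ix_iT_i^{-1}$. They have degree $\xi$, and $x_i$ acts on $\MF_{\mathbf q}$ by $x(q_i)$.

\begin{lemma}\label{lm:dots}
\begin{enumerate}
\item In an oriented diagram $D$, use $x_i$ on upward strands and $-x_i$ on downward strands. The resulting endomorphism of $C(D)$ only depends on the component of the link. A cobordism map intertwines the dots of link components which lie on the same component of the cobordism.
\item If $c_i=c_{i+1}$, then $x_i-x_{i+1}$ factors through the saddle $\id\to\cup_i\cap_i$.
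\end{enumerate}
\end{lemma}

\begin{proof}
Whether a functor intertwines two dots only depends on its isomorphism class. The dot $x_1$ commutes with line bundles and with all functors which do not involve the first strand. The braids which take the first position to itself are generated by the $T_i$ with $i\geq2$ and by $T_1^2$, which is a shift of $\cE_2^{-1}$. So braids carry dots along their strands. Moving a strand to the first position shows that its dot also commutes with cups and caps on other strands.

The endomorphisms of the object $\cup_1(R)$ form the homology of the unknot, which is free over $R$. So $x_1+x_2$ vanishes on this object, because it does at split points. Now consider any cup in $D$, together with the part of $D$ below it. This tangle is isotopic to one in which the cup comes first, followed by functors that carry its two dots along. Hence the sum of the two dots vanishes here as well. Caps are treated by adjunction. An elementary cobordism commutes with the dots outside the region where it takes place, and (1) follows.

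For (2), the relation $x_iT_i=T_ix_{i+1}$ shows that $x_i-x_{i+1}$ vanishes after composition with $T_i\to\id$. Now use the triangle.
\end{proof}

\begin{proposition}\label{prp:lee}
Over a split point, $C(D)$ is a direct sum of lines indexed by the orientations of $D$. For a cobordism without closed components, the matrix entry between two orientations is non-zero if and only if they extend to an orientation of the cobordism.
\end{proposition}

\begin{proof}
Choose a point $q_c$ over each $y_c$. By Lemma \ref{lm:split} there is one line for each labelling of the strands by $q_c$ or $\bar q_c$ which changes exactly at cups and caps. These labellings are the orientations. The lines are the joint eigenspaces of the dots, so isotopies preserve them. The adjunction maps of an equivalence are isomorphisms, which proves the claim for births, deaths and saddles. Without closed components an extension of the orientations is unique, so there is no cancellation in a composition.
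\end{proof}

\subsection{Comparison with the Lee complex}
By the Lee complex over $\C[t_0]$ we mean the complex of the Frobenius algebra $\C[t_0,x]/(x^2-t_0)$, see \cite{Kho}.

\begin{proposition}\label{prp:compare}
Set all $y_c=0$. Suppose that either $t_j=0$ for all $j>0$, or that $t_1=\cdots=t_g=0$ and $D$ has at most $2g$ crossings. Then $C(D)$ is obtained from the Lee complex over $\C[t_0]$ by extension of scalars. A generator of homological degree $i$ and quantum degree $q$ has degree $i(\xi+\eta)/2-q\xi/2$.
\end{proposition}

\begin{proof}
First keep the $t_j$ as variables. By Lemma \ref{lm:kernels}, $C(D)$ is an iterated cone of the complexes of the resolutions of $D$. The homology of a resolution is a tensor power of that of the unknot. In particular it is free over $R$, and our normalization puts its generators in the stated degrees. By homological perturbation we can replace each of these complexes by its homology, and get a differential $\partial_1+\partial_2+\cdots$, where $\partial_m$ raises the height in the cube by $m$. The differential has degree $(\xi+\eta)/2$. Comparing coefficients of $\eta$, we see that the entries of $\partial_m$ are sums of monomials $t_{j_1}\cdots t_{j_l}$ with $2(j_1+\cdots+j_l)=m-1$. So $\partial_1$ is defined over $\C[t_0]$, and under either hypothesis the other terms vanish.

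Orient the circles in each resolution by the checkerboard shading of $D$. The edge maps have degree $\xi/2$ and commute with the dots, so they are scalar multiples of Lee's multiplication and comultiplication. The scalars are non-zero by Proposition \ref{prp:lee}. The faces anticommute, and the composition of Lee's maps along two edges of a face is non-zero. So the scalars differ from the usual signs by a $\C^\ast$-valued cocycle on the cube, which is removed by rescaling the vertices.
\end{proof}

Setting all variables to $0$ gives Khovanov homology, which is non-zero, finite dimensional and invariant as a bigraded space. Hence isotopies induce maps of degree $0$, and an oriented cobordism $S$ induces a map of degree $-\chi(S)\xi/2$.

\section{Torus links and Hilbert schemes}\label{sec:torus}

From now on we set $t_{2g+1}=1$, $\xi=2g+1$ and $\eta=2$, so that all remaining variables have positive weight. Let $B=\Spec\C[t_0,\ldots,t_{2g}]$, and let $\cC\to B$ be the family of affine curves $x^2=t(y)$. Each is integral, and is compactified by one smooth point $\infty$ to a curve of arithmetic genus $g$. Products of $B$-schemes are taken over $B$.

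Let $H_n$ be the relative Hilbert scheme of $n$ points on $\cC$. The family is versal at the singular points of its fibres, so $H_n$ is smooth \cite{She}. Let $Z_n$ be the scheme of flags of ideals $\cO_\cC=I_0\supset\cdots\supset I_n$ with quotients of length one. It is projective over $\cC^n$, and hence over $R=\cO(B)[y_1,\ldots,y_n]$.

\begin{lemma}\label{lm:lci}
The scheme $Z_n$ is a local complete intersection, flat over $B$ with integral fibres of dimension $n$. Its dualizing sheaf over $R$ is trivial.
\end{lemma}

\begin{proof}
Given $I_{i-1}$ and $y_i$, the ideal $I_i$ corresponds to an $x$-invariant line in the plane $I_{i-1}/(y-y_i)I_{i-1}$. This condition is the vanishing of a section of the relative tangent bundle of a $\PP^1$-bundle. So all components of the fibres have dimension at least $n$. There are finitely many invariant lines unless $x$ acts by zero on the plane. In that case $y_i$ is a multiple root of $t$ and occurs among $y_1,\ldots,y_{i-1}$. In a fibre over $B$, the locus where some $y_i$ is a multiple root therefore has dimension less than $n$. Its complement is the $n$-th power of the smooth part of the curve. This proves the first claim, and the second follows from the adjunction formula.
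\end{proof}

Let $D_n^\pm$ be the closure of the positive or negative full twist on $n$ strands of distinct colours. Orient $a$ strands upward and $b$ downward, and put $d=a-b$. On $H_n$ and $Z_n$ define
\begin{equation}\label{eq:theta}
\Theta=\det(\cO/I_n)\Big\langle\frac{d^2-n}{2}\,\xi-\Big(\binom a2+\binom b2\Big)\eta\Big\rangle.
\end{equation}
For fixed $d$ this graded line bundle is preserved by the map $H_n\times\A^1\to H_{n+2}$, $(I,y_c)\mapsto(y-y_c)I$. Indeed, the weight of the determinant goes up by $\xi+n\eta$, and the shift goes down by the same amount. By a \emph{functional} on $C(D)$ we mean a map $C(D)\to R[\beta^{\pm1}]$.

\begin{proposition}\label{prp:torus}
We have $C(D_n^\mp)\simeq\RG(Z_n,\Theta^{\pm1})[\beta^{\pm1}]\langle-n\xi/2\rangle$. Functionals on $C(D_n^\mp)$ of degree $e-n\xi/2$ correspond to classes of degree $e$ in $H^\ast(Z_n,\Theta^{\mp1})$. The $i$-th dot has square $t(y_i)$, and it acts on cohomology as the function $x_i$ plus terms which raise the cohomological degree.
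\end{proposition}

\begin{proof}
Draw the diagram with $n$ nested cups, the braid on the left $n$ strands, and $n$ nested caps. The cups give a line bundle on a smooth subscheme $\Lambda\subset U_{\mathbf c}$. The map which keeps the first $n$ steps of a flag identifies $\Lambda$ with $F_{(c_1,\ldots,c_n)}$, and so retracts $U_{\mathbf c}$ onto $\Lambda$. By adjunction the caps compute morphisms out of this line bundle, with the identity in degree $-n\xi/2$.

Since $\cE_1\cong\id$, Lemma \ref{lm:kernels} gives $\cE_i\cong(T_{i-1}\cdots T_1T_1\cdots T_{i-1})^{-1}\langle(i-1)\eta\rangle$. So the negative full twist is $\cE_1\otimes\cdots\otimes\cE_n\langle-\binom n2\eta\rangle$. The normalization adds $\xi$ for each parallel pair of strands and $\eta-\xi$ for each antiparallel pair, and the result is the shift in (\ref{eq:theta}). Hence
\[
C(D_n^\mp)\simeq\RG\big(\Lambda,\mathcal End(\cO_\Lambda)\otimes\Theta^{\pm1}\big)\langle-n\xi/2\rangle.
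\]
By Lemmas \ref{lm:crit} and \ref{lm:lci}, formula (\ref{eq:koszul}) applies with $Z=Z_n$.

We claim that $\mathcal End(\cO_\Lambda)$ is the sum of its cohomology sheaves in $D(\Lambda)$. Let $\iota\colon\Lambda\to U^0$ be the inclusion into the zero locus of $W$. Because of the retraction, $\Lambda\times_{U^0}\Lambda$ is a derived formal group over $\Lambda$. In characteristic $0$ the exponential map identifies it with its Lie algebra \cite[Ch.~7, \S3]{GR}, that is,
\[
\iota^\ast\iota_\ast\cO_\Lambda\simeq\Sym(\mathbb L_{\Lambda/U^0}).
\]
The cotangent complex here is the map $dW$ from $\cO_\Lambda$ to the conormal bundle of $\Lambda$ in $U_{\mathbf c}$, placed in cohomological degrees $-2$ and $-1$. For $j\geq n$ the dual of its $j$-th symmetric power is the full Koszul complex of $dW$, which is $\cO_{Z_n}[-2j]$. So $\cO_{Z_n}[-2n]$ is a summand before $\beta$ is inverted, and its $\beta$-linear extension proves the claim.

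The description of functionals follows from Grothendieck duality and Lemma \ref{lm:lci}. The trace has degree $-n\xi$, as each equation of $Z_n$ has weight $\xi$. Finally, a dot is an endomorphism of $\cO_\Lambda$, and these endomorphisms form the homology of an unlink, which is free over $R$. So we can check at split points that it has square $t(y_i)$ and acts on the cohomology sheaf $\cO_{Z_n}$ by $x_i$. Its other components are higher extensions of $\cO_{Z_n}$ by itself.
\end{proof}

The functional for the positive full twist can now be written down. Assume $a\geq b$ and let
\begin{equation}\label{eq:alpha}
\alpha=1\wedge y\wedge\cdots\wedge y^{a-1}\wedge x\wedge xy\wedge\cdots\wedge xy^{b-1}\in H^0(Z_n,\Theta).
\end{equation}
By (\ref{eq:theta}) it is a functional on $C(D_n^+)$ of degree $(d^2-|d|-n)\xi/2$. It does not vanish at the ideal $p(y)\mathfrak m_q^{d}$, where $\deg p=b$ and $x(q)\neq0$, because $y$ is a local coordinate at $q$.

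For the negative full twist we need results of Haiman. Let $\mathcal B$ be the tautological bundle on $\Hilb^n(\A^2)$, and $\cP_n$ the push-forward of the structure sheaf of the isospectral Hilbert scheme. Then $\cP_n$ is an $S_n$-equivariant vector bundle, generated by the functions on $(\A^2)^n$, with $\cP_n^{S_n}=\cO$. Pulling $\cP_{n-1}$ back to the smooth nested Hilbert scheme and taking the derived push-forward gives $\cP_n$ \cite[Thm.~3.1 and \S3.8]{Hai1}. Furthermore, $\cP_n\otimes\mathcal B^{\otimes l}$ has no higher cohomology for $l\geq0$ \cite[Thm.~2.1]{Hai2}.

\begin{lemma}\label{lm:haiman}
Let $Z_{n,l}$ be the scheme of partial flags $I_{n-l}\supset\cdots\supset I_n$. The derived push-forward of its structure sheaf to $H_n$ is the restriction of $\cP_n^{S_{n-l}}$. In particular, that of $\cO_{Z_n}$ is the restriction of $\cP_n$. Moreover, $H^i(Z_n,\Theta)=0$ for $i>0$.
\end{lemma}

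\begin{proof}
The equation of the curve is a section of $\mathcal B$ on $\Hilb^n(\A^2)\times B$ with zero scheme $H_n$. The nested scheme $Z_{n,1}$ is cut out by the same section, and $Z_{n,l}=Z_{n-1,l-1}\times_{H_{n-1}}Z_{n,1}$. All of these are images of $Z_n$, so they have the expected dimension. Hence they are local complete intersections, and the fibre products are Tor-independent. The first claim follows by base change and induction. The Koszul complex resolves $\Theta$ by the bundles $\bigwedge^j\mathcal B^\vee\otimes\det\mathcal B=\bigwedge^{n-j}\mathcal B$, which gives the vanishing.
\end{proof}

Let $J\to B$ be the compactified Jacobian. It parametrizes torsion free sheaves $\cM$ of rank one and degree $0$ on the compactified curves, and we trivialize these at $\infty$. It is flat and projective over $B$, with integral Gorenstein fibres of dimension $g$ \cite{AIK}. The Abel map $H_n\to J$ sends $I$ to $I(n\infty)$.

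For $n\geq2g-1$ the spaces $\Hom(\cM,\cO(n\infty))$ form a vector bundle $E_n$ on $J$. For $n\geq2g$ the quotient $E_n/E_{n-1}$ is trivialized by the leading coefficient at $\infty$, and $H_n$ is the affine bundle of those elements of $E_n$ whose leading coefficient is $1$, compare \cite{AK}. So $J$ is smooth, and the push-forward of $\cO_{H_n}$ has an increasing filtration with associated graded
\begin{equation}\label{eq:tower}
\C[p_1,\ldots,p_{n-2g}]\otimes\Sym\big(E_{2g-1}^\vee\langle n\rangle\big),
\end{equation}
where $p_j$, the coordinate on $E_{n-j}/E_{n-j-1}$, has weight $j$.

The theta bundle on $J$ is the inverse determinant of the cohomology of $\cM((g-1)\infty)$. It pulls back to $\det(\cO/I)$, and we denote it by $\Theta$ as well. For fixed $d$, the remark after (\ref{eq:theta}) shows that one grading of it matches (\ref{eq:theta}) for all $n$. It is relatively ample \cite{Est}. The canonical bundle of $J$ is trivial, since $J$ is a group scheme over $B$ away from codimension two. By relative Kodaira vanishing $\Theta$ has no higher cohomology, and it is a principal polarization on smooth fibres. By duality,
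\begin{equation}\label{eq:delta}
\RG(J,\Theta^{-1})=\cO(B)\cdot\delta,\qquad\delta\in H^g(J,\Theta^{-1}).
\end{equation}
Let $\delta_n$ be the pull-back of $\delta$ to $Z_n$. It is a functional on $C(D_n^-)$ of degree $\deg\delta-n\xi/2$.

\begin{proposition}\label{prp:stable}
For all sufficiently large $n$ the following hold.
\begin{enumerate}
\item $H^i(Z_n,\Theta^{-1})=0$ for $i>g$.
\item $\RG(Z_n,\Theta^{-1})$ is equivalent to a complex of free $\cO(B)$-modules in which $\delta_n$ is one generator, and all other generators have larger degree.
\item $(x_1-x_2)\delta_n\notin(y_1-y_2)H^g(Z_n,\Theta^{-1})$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma \ref{lm:haiman} the complex is $\RG(H_n,\cP_n\otimes\Theta^{-1})$, and $H_n$ is affine over $J$. This gives (1). Shift weights so that $\delta$ has weight $0$, and fix $w_0>(3g+1)(\xi+\eta)/2$. We determine the cohomology in weights at most $w_0$.

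We use the following bound. Let $Y$ be a smooth $\C^\ast$-variety, projective over the spectrum of a positively graded ring. If the derived fibres of an equivariant perfect complex at the fixed points have weights at least $w$, then so does its cohomology. Indeed, the cohomology with support in a Bia\l ynicki-Birula stratum is filtered by the cohomology of the restriction to the fixed component, tensored with functions along the stratum and with normal directions, and these only add non-negative weights.

The fibres of $\cP_n$ at the fixed points of $H_n$ are quotients of $\C[x_i,y_i]$, and a monomial of weight at most $l$ involves at most $l$ points. So an isotypic summand of $\cP_n$ without $S_{n-l}$-invariants has weights greater than $l$ there. The weights of $\Theta^{-1}$ at the fixed points are bounded independently of $n$, as it comes from $J$. We can therefore fix $l\geq2$, independent of $n$, such that every irreducible representation of $S_n$ which occurs in the cohomology in weight at most $w_0$ has $S_{n-l}$-invariants.

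These invariants are computed by $Z_{n,l}$. Let $Y_l$ be the scheme of flags $\cM_0\supset\cdots\supset\cM_l$, with $\cM_0\in J$ and quotients of length one supported on $\cC$. Then $Z_{n,l}=H_{n-l}\times_JY_l$, so $Y_l$ has dimension $\dim J+l$. The bundle $\Theta$ is pulled back by the other map $Y_l\to J$, given by $\cM_l(l\infty)$. Over this copy of $J$ we build $Y_l$ as in Lemma \ref{lm:lci}, choosing $l$ times a value $y_i$ and an $x$-invariant line in a plane. At each step the Koszul complex on $\PP^1$ shows that the derived push-forward of the structure sheaf is free on $1$ and $x_i$. So (\ref{eq:delta}) gives
\[
\RG(Y_l,\Theta^{-1})=\cO(\cC^l)\cdot\delta.
\]
Now filter $\RG(Z_{n,l},\Theta^{-1})$ by (\ref{eq:tower}) for $H_{n-l}$. Push forward to $J\times\A^l$ using $\cM_0$, and apply the bound. The terms with $\Sym^j$ have weights at least $j(n-l-c)-c$, for a constant $c$ independent of $j$ and $n$. For large $n$, only $j=0$ contributes in weights at most $w_0$. In these weights $H^\ast(Z_{n,l},\Theta^{-1})$ is therefore concentrated in cohomological degree $g$, and agrees with a free $\cO(\cC^l)$-module whose basis consists of $\delta_n$ and elements of positive weight.

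This gives (3): by symmetry we may use the last two points, and average over $S_{n-l}$. By the choice of $l$ it also follows that, in weights at most $w_0$, the homology of $\RG(Z_n,\Theta^{-1})\otimes^L_{\cO(B)}\C$ lies in cohomological degree $g$ and is spanned by $\delta_n$ and classes of positive weight. All other classes have weight above $w_0$ and cohomological degree at least $-(2g+1)$, so their degree exceeds that of $\delta$. A minimal free model now gives (2).
\end{proof}

\begin{lemma}\label{lm:pair}
Let $n$ be large. Give the first two strands of $D^-_{n+2}$ the same colour and opposite orientations, and let $\sigma\colon C(D^-_{n+2})\to C(D^-_n)\otimes C(O)$ be induced by the saddle between them. Then $\delta_{n+2}\circ(x_1-x_2)$ is a non-zero constant times $(\delta_n\otimes\varepsilon)\circ\sigma$.
\end{lemma}

\begin{proof}
By Lemma \ref{lm:dots}(2) it equals $\psi\circ\sigma$, for a functional $\psi$ of the same degree as $\delta_n\otimes\varepsilon$. By Proposition \ref{prp:stable}(2), $\psi$ is a constant multiple of $\delta_n\otimes\varepsilon$. By parts (1) and (3) of that proposition and Proposition \ref{prp:torus}, the constant is not zero.
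\end{proof}

\section{A calculation at a nodal curve}\label{sec:node}

Let $f(y)$ be the monic multiple of the Taylor polynomial of degree $g$ of $(1+y)^{-1/2}$, and let $b\in B$ be the point
\begin{equation}\label{eq:point}
t(y)=(y+1)f(y)^2.
\end{equation}
Then $t_0\neq0$ and $t_1=\cdots=t_g=0$. Differentiating gives $f+2(y+1)f'=(2g+1)y^g$, so the roots of $f$ are simple and different from $-1$. Thus $\cC_b$ is a rational curve with $g$ nodes.

For $k,N\geq1$ let
\[
\cZ=\Spec\big(\cO(B)[x_0]/(x_0^2-t_0)\big)\times(Z_N)^k.
\]
It carries $kN+1$ points $(x_c,y_c)$ of the curve, where $y_0=0$. We write $\Theta$ for the product of the $k$ theta bundles, and $\boldsymbol\delta\in H^{kg}(\cZ,\Theta^{-1})$ for the product of the classes $\delta_N$.

\begin{proposition}\label{prp:cancel}
Given $g$, $k$, $\mu$ and $\gamma$, the following holds for large $N$. Let $\Pi=\prod x_c^{\mu_c}$ with $0\leq\mu_c\leq\mu$, and let $\rho$ be a non-zero constant times a product of at most $\gamma$ of the $x_c$, repetitions allowed. If $\varphi\in H^{kg}(\cZ,\Theta^{-1})$ satisfies
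\[
\Pi\varphi=\Pi\rho\,\boldsymbol\delta,
\]
then $\varphi\notin\mathfrak m_bH^{kg}(\cZ,\Theta^{-1})$.
\end{proposition}

We first treat a single node $uv=\tau$ with $k$ groups of $M=2h$ points $(u_a,v_a)$. The variety $\mathcal A=\Spec\C[\tau,u_a,v_a]/(u_av_a-\tau)$ is toric. Its characters are the integral affine functions $\ell$ on the cube $Q=[0,1]^{kM}$, where $\tau$, $u_a$, $v_a$ correspond to $1$, $z_a$, $1-z_a$. Let $S_j$ be the sum of the coordinates $z_a$ in the $j$-th group. Cutting $Q$ along the hyperplanes $S_j\in\Z$ defines a toric variety $\cT$, projective over $\mathcal A$.

For one group and $0\leq i<M$ consider the section
\[
\Delta_i=v^i\wedge\cdots\wedge v\wedge1\wedge u\wedge\cdots\wedge u^{M-1-i}
\]
of $\Theta$ on the Hilbert scheme of $uv=\tau$. These sections have no common zero, as one sees by passing to an initial ideal. At distinct points with $\tau\neq0$, $\Delta_i$ evaluates to the Vandermonde determinant in the $u_a$ times $\tau^{i(i+1)/2}\prod u_a^{-i}$. This monomial corresponds to $i(i+1)/2-iS_j$, which is the smallest of these functions exactly for $i\leq S_j\leq i+1$. As $\Theta$ is ample relative to the Hilbert--Chow morphism, the closure of the graph of the rational map from $\mathcal A$ to the $k$ Hilbert schemes is finite over the blow-up of these monomials. So its normalization is $\cT$, and $\cT$ maps to the Hilbert schemes.

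Trivialize $\Theta$ over the open torus by the sections $\Delta_h$. Let $\psi$ be the piecewise linear function with $\psi(h+e)=e(e-1)/2$ for $e\in\Z$. It is non-negative and vanishes exactly on $[h,h+1]$. By \cite[\S3.5]{Ful},
\[
H^\ast(\cT,\Theta^{-1})=\bigoplus_\ell H^\ast(Q,Q_\ell),\qquad Q_\ell=\Big\{\ell<\sum_j\psi(S_j)\Big\},
\]
and monomials act by restriction. For $\ell=0$ the summand is one-dimensional and lies in cohomological degree $k$. Let $\lambda$ be the projection onto it.

\begin{lemma}\label{lm:toric}
The map $\lambda$ vanishes on multiples of $\tau$. If $h$ is large compared with $k$ and $\mu$, then $\lambda$ factors through multiplication by $\prod(u_a-v_a)^{\mu_a}$, for any $0\leq\mu_a\leq\mu$.
\end{lemma}

\begin{proof}
The first claim holds because $Q_{-1}=Q$. For the second, choose a vertex $z^\ast$ of $Q$ with all $S_j=h$. In the $j$-th factor of $Q$ consider paths from $(0,\ldots,0)$ through $z^\ast$ to $(1,\ldots,1)$ which are monotone in each coordinate, parametrized by $S_j$. Along such a path $e=|S_j-h|$ equals $\sum_a|z_a-z_a^\ast|$, and $\psi\geq e(e-1)/2$. Let $P$ be a product of $k$ such paths. Then $\lambda$ is evaluation of the $0$-component on $(P,\partial P)$.

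The monomials of $\prod(u_a-v_a)^{\mu_a}$ are the $\ell_\ast-\ell_{\mathbf n}$, where
\[
\ell_\ast=\sum_a\mu_a|z_a-z_a^\ast|,\qquad\ell_{\mathbf n}=\sum_an_a\big(2|z_a-z_a^\ast|-1\big),\qquad0\leq n_a\leq\mu_a.
\]
On each path the contribution to $\ell_\ast-\sum\psi$ is at most $\mu e-e(e-1)/2$. This is bounded above in terms of $\mu$, and at the ends $e=h$ it tends to $-\infty$ with $h$. So $\partial P\subset Q_{\ell_\ast}$ for large $h$. The paths form a convex set, so evaluation of the $\ell_\ast$-component on $(P,\partial P)$ is a functional $\lambda_\ast$ which does not depend on $P$.

We claim that $\lambda_\ast\circ\prod(u_a-v_a)^{\mu_a}=\pm\lambda$. The term $\mathbf n=0$ gives $\pm\lambda$. For $\mathbf n\neq0$ it suffices to find $P\subset Q_{\ell_{\mathbf n}}$, since then $H^k(Q,Q_{\ell_{\mathbf n}})$ evaluates to zero on $P$. Consider one group, let $\nu$ be the sum of its $n_a$, and let $\ell'$ be its contribution to $\ell_{\mathbf n}$. Then $\ell'\leq\min(\nu,2\mu e-\nu)$ on every path. Put $\nu_0=(2\mu+1)^2$.

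If $\nu=0$, then $\ell'-\psi\leq0$. If $\nu>\nu_0$, then $\ell'-\psi<0$ on every path. If $0<\nu\leq\nu_0$, choose a path which changes the coordinates with $n_a\neq0$ at its two ends. For $e\leq h-\nu_0$ we then have $\ell'=-\nu<0$, and for larger $e$ we have $\psi>\nu_0\geq\ell'$ if $h$ is large. So $\ell'-\psi<0$ again. Since $\nu>0$ for at least one group, the product of these paths lies in $Q_{\ell_{\mathbf n}}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prp:cancel}]
By the Morse lemma with parameters, the family $\cC$ near the $i$-th node is $uv=\tau_i$ with $x=u-v$. The functions $\tau_1,\ldots,\tau_g$ are part of a coordinate system at $b$, and we restrict to a formal slice with these coordinates. Choose $h\geq2$ as in Lemma \ref{lm:toric}, and let $N\geq gM+\gamma$. In each factor $Z_N$ place $M$ points near each node, using only points whose $x_c$ does not divide $\rho$. Place all the other points along disjoint sections on which $x\neq0$, including the section $x_0=\sqrt{t_0}$.

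This maps $\cT^g$, pulled back to the completion of $\mathcal A^g$ at its fixed point, to the product of the isospectral Hilbert schemes. Here the products $\cT^g$ and $\mathcal A^g$ are over $\C$. By Lemma \ref{lm:haiman} we can pull back $\varphi$. The functional $\lambda^{\otimes g}$ extends to the completion and vanishes on multiples of the $\tau_i$. The function $\rho$ becomes a unit of $\C[[\tau_1,\ldots,\tau_g]]$, as do the factors of $\Pi$ which belong to the other points. So Lemma \ref{lm:toric} gives
\[
\lambda^{\otimes g}(\varphi)=\rho(0)\,\lambda^{\otimes g}(\boldsymbol\delta),
\]
and it remains to show $\lambda^{\otimes g}(\boldsymbol\delta)\neq0$.

For one group of points, the walls $S_j=h$ and $S_j=h+1$ give two projective lines which meet in a point. They parametrize the ideals $(uv,\,c_1u^{M-i}+c_2v^i)$, for $i=h$ and $i=h+1$, and their limits. Let $G$ be their union. The bundle $\Theta$ has degree one on each line, so $H^1(G,\Theta^{-1})$ is the fibre at the common point and has character $0$. Restriction from $\cT^g$ to $G^{kg}$ is equivariant, so on $H^{kg}$ it factors through $\lambda^{\otimes g}$. It is therefore enough to show that the Abel map $G^g\to J_b$ is non-zero on $H^g(\Theta^{-1})$. Equivalently, the trace
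\[
H^0(G^g,\omega\otimes\Theta)\to H^0(J_b,\omega\otimes\Theta)
\]
should be non-zero.

The bundle $\omega_G\otimes\Theta$ is trivial. Its generator has a simple pole at the common point on both lines, and no other pole. The gluing parameter of the above ideals at the node is a constant times $c_1/c_2$. So each of the $2^g$ components of $G^g$ is identified, over $J_b$, with the compactification $(\PP^1)^g$ of the Jacobian $(\C^\ast)^g\subset J_b$. Over the Jacobian the trace is the sum of the $2^g$ resulting forms. At a given corner of $(\PP^1)^g$, exactly one of them has a pole along all $g$ boundary divisors. So the sum has a non-zero iterated residue there.
\end{proof}

\section{The adjunction inequality}\label{sec:proof}

In this section we prove Theorem \ref{thm:main}. Choose $g$ such that $K$ has a diagram with at most $2g$ crossings, and put
\[
\kappa=2g(\Sigma)+\sum_i\big(d_i^2-|d_i|\big).
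\]

\subsection{A cobordism to torus links}
We view $\Sigma$ as a cobordism from $K$ to the empty link in the punctured positive definite manifold $\overline X$. By Wall's theorems, simply connected $4$-manifolds with isomorphic forms are stably diffeomorphic \cite{Wal2}, and if the form of such a manifold $Y$ is indefinite, then all isometries of the form of $Y\#(S^2\times S^2)$ come from diffeomorphisms \cite{Wal1}. If the form is odd, we also have $Y\#(S^2\times S^2)\cong Y\#\CP\#\CPb$. So for some $k\geq1$ there is a diffeomorphism
\[
\overline X\,\#\,k(\CP\#\CPb)\cong(r+k)\CP\,\#\,k\CPb
\]
which matches the diagonal bases. On the left we have $k$ disjoint spheres of square $-1$ which miss $\Sigma$. Make them and $\Sigma$ transverse to the standard spheres on the right.

Replace each of the $k$ spheres by $N$ nearby projective lines in its summand $\CPb$, all passing through one point off the standard spheres. Give these $kN$ lines distinct colours, and give $\Sigma$ a further colour $0$, with $y_0=0$. Remove a ball around each of the $k$ points, a ball which meets $\Sigma$ in a disc, and tubular neighbourhoods of the standard spheres. What is left is $S^4$ with some balls removed. After joining the incoming boundary spheres along arcs, and likewise the outgoing ones, we get a coloured cobordism in $S^3\times[0,1]$
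\[
K\sqcup(D_N^-)^{\sqcup k}\ \longrightarrow\ O\sqcup\bigsqcup_{j=1}^kD^-_{n_j}\sqcup\bigsqcup_{i=1}^{r+k}D^+_{n_i'}.
\]
The components of each torus link are Hopf fibres, so they can be put in any order. By the choice of diffeomorphism, $D^-_{n_j}$ consists of oppositely oriented pairs of equal colour, followed by one upward strand for each of the $N$ colours of the $j$-th sphere. Let $m_c$ be the total number of these pairs of colour $c$. It is bounded independently of $N$. The link $D^+_{n'_i}$ consists of such pairs and $|d_i|$ parallel strands of colour $0$, where $d_i=0$ for $i>r$.

Let $\Psi$ be the map of this cobordism, followed by the functionals $\alpha$ from (\ref{eq:alpha}) on the positive torus links. Put
\[
\Phi=(\varepsilon\otimes\delta_{n_1}\otimes\cdots\otimes\delta_{n_k})\circ\Psi,
\]
a functional on $C(K)\otimes C(D_N^-)^{\otimes k}$. Each outgoing component adds $\xi/2$ to the degree of the cobordism map and $-\xi/2$ to that of the functionals. Hence
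\begin{equation}\label{eq:degree}
\deg\Phi=(\kappa-1)\xi/2+k(\deg\delta-N\xi/2).
\end{equation}

\subsection{The functional does not vanish}
A punctured Seifert surface of genus $g'$ gives a map $E\colon C(O)\to C(K)$. Let $C=C(O)\otimes C(D_N^-)^{\otimes k}$ and $\varphi=\Phi\circ E$. By Proposition \ref{prp:torus}, functionals on $C$ are classes in $H^\ast(\cZ,\Theta^{-1})$, and $\boldsymbol\delta$ is $\varepsilon\otimes\delta_N^{\otimes k}$ up to a constant.

\begin{lemma}\label{lm:nonzero}
For large $N$, the component of $\varphi$ in $H^{kg}(\cZ,\Theta^{-1})$ is not contained in $\mathfrak m_bH^{kg}(\cZ,\Theta^{-1})$.
\end{lemma}

\begin{proof}
Let $\Xi\colon C\to C$ be $\Psi\circ E$, followed by a saddle and a death for each of the pairs in the links $D^-_{n_j}$. By Lemma \ref{lm:dots}, the difference $x_1-x_2$ on a pair of colour $c$ can be moved through $\Psi\circ E$ and becomes $\pm2x_c$. Applying Lemma \ref{lm:pair} to one pair after another, we get
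\begin{equation}\label{eq:tubed}
\varphi\circ\prod_cx_c^{m_c}=\mathrm{const}\cdot\boldsymbol\delta\circ\Xi
\end{equation}
with a non-zero constant.

We determine the effect of $\Xi$ on homology. The complex $\RG(\cZ,\Theta)$ is a derived tensor product of modules by Lemmas \ref{lm:lci} and \ref{lm:haiman}, so it has no higher cohomology. The homology of $C$ is therefore $H=H^0(\cZ,\Theta)$. This is a torsion free module of rank one over the domain $\mathcal R=R[x_c]/(x_c^2-t(y_c))$, and it is invertible where all $x_c\neq0$. Since $\Xi$ commutes with the dots, it acts on $H$ by an element $\zeta\in\mathcal R[\prod x_c^{-1}]$.

We claim that $\zeta$ has no zero over a split point. Each component of the cobordism which defines $\Xi$ contains exactly one incoming circle, so an orientation of the incoming link extends uniquely. The induced orientation of $D^+_{n_i'}$ corresponds to a flag which ends in an ideal $p(y)\mathfrak m_q^{|d_i|}$, where $\alpha$ does not vanish. So the claim follows from Proposition \ref{prp:lee}.

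Each $x_c$ is prime in $\mathcal R$. Indeed, $\mathcal R/(x_c)$ is a flat family of products of integral curves over an integral base, namely $x_0=0$ for $c=0$, and $x_0^2+t_1y_c+\cdots+y_c^{2g+1}=0$ otherwise. As $\mathcal R$ is positively graded, its units are constant. Hence $\zeta$ is a non-zero constant times $\prod x_c^{e_c}$, with $e_c\in\Z$.

Next we show $e_c\geq m_c$. Localize $R$ at the prime $t(y_c)$. Then all points lie in the smooth part of the curve, so the homology of the target of $\Psi$ is free of rank one over the algebra obtained by adjoining one square root for the dot of each component. There are $2m_c+1$ components of colour $c$. Let $x_c$ be the dot of the one which is not in a pair, and let $x'$ run through the dots of the others. The image of $\Psi\circ E$ is killed by all $x'-x_c$, so it is divisible by $\prod(x'+x_c)$. A saddle identifies the two dots of a pair, and $(x'+x_c)^2=2x_c(x'+x_c)$. So the image of $\Xi$ is divisible by $x_c^{m_c}$.

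Counting Euler characteristics as for (\ref{eq:degree}) gives $\deg\Xi=(\gamma+\sum m_c)\xi$, where $\gamma=g'+\kappa/2$ is independent of $N$. Therefore
\[
\zeta=\rho\prod_cx_c^{m_c},
\]
where $\rho$ is a non-zero constant times a product of $\gamma$ of the $x_c$.

Compose (\ref{eq:tubed}) once more with $\prod x_c^{m_c}$. The left side becomes $\Pi\varphi$, where $\Pi=\prod t(y_c)^{m_c}\in R$. An endomorphism of $C\simeq H[\beta^{\pm1}]$ is the sum of its effect on $H$ and of terms in $\Ext^{>0}_R(H,H)$. The latter do not contribute on the right side, because $H^i(\cZ,\Theta^{-1})=0$ for $i>kg$. After absorbing the constant into $\rho$ we get $\Pi\varphi=\Pi\rho\,\boldsymbol\delta$. Now Proposition \ref{prp:cancel} applies, with $\mu_c=2m_c$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Choose $N$ large enough for Proposition \ref{prp:stable} and Lemma \ref{lm:nonzero}. Let $\mathcal N$ be the complex of functionals on $C(D_N^-)^{\otimes k}$, and regard $\Phi$ as an $\cO(B)$-linear map $C(K)\to\mathcal N$. We restrict it to the closure of the $\C^\ast$-orbit of $b$, that is, along the graded homomorphism $\cO(B)\to\C[a]$ given by
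\[
t(y)=(y+a)\,a^{2g}f(y/a)^2.
\]
Top cohomology commutes with base change, and $C(O)$ is free on $1$ and $x$. So by Lemma \ref{lm:nonzero} one of the classes $\Phi(E(1))$ and $\Phi(E(x))$ is non-zero at $a=1$. Being homogeneous, it is not $\C[a]$-torsion.

On this line $t_1=\cdots=t_g=0$, and $t_0$ is a non-zero multiple of $a^{2g+1}$. By Proposition \ref{prp:compare}, $C(K)$ is the Lee complex with scalars extended to $\C[a]$. Modulo torsion its homology is generated by two classes of homological degree $0$ and quantum degrees $s(K)\pm1$ \cite{Ras,Kho}. Their degrees are at most $(1-s(K))\xi/2$, and $\Phi$ is non-zero on one of them.

By Proposition \ref{prp:stable}(2), every non-zero homology class of the restriction of $\mathcal N$ has degree at least $k(\deg\delta-N\xi/2)$. With (\ref{eq:degree}) we get
\[
(1-s(K))\xi/2+(\kappa-1)\xi/2\geq0,
\]
which is $s(K)\leq\kappa$.
\end{proof}

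\section{Consequences}

\begin{proof}[Proof of Theorem \ref{thm:ball}]
The manifold $V\cup B^4$ is simply connected and has $b_2=0$. Apply Theorem \ref{thm:main} to both of its orientations, and use $s(\overline K)=-s(K)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:conway}]
A knot is slice in a punctured homotopy sphere if and only if its $0$-trace, with reversed orientation, embeds in that homotopy sphere \cite[Lm.~3.5]{MP}. By \cite{Pic} the Conway knot shares its $0$-trace with a knot whose Rasmussen invariant is non-zero.
\end{proof}

Recall that a knot is \emph{H-slice} in $X$ if it bounds a null-homologous disc in $X\setminus\mathring B^4$. The next statement rules out the use of $s$ in the construction of exotic definite manifolds proposed in \cite{MP}.

\begin{corollary}
Suppose that the $0$-surgeries on $K$ and $K'$ are homeomorphic, preserving orientation. If $K$ is H-slice in a closed, simply connected, negative definite $4$-manifold, then $s(K')\leq0$.
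\end{corollary}

\begin{proof}
By \cite[Lm.~3.3]{MP}, $K'$ is H-slice in a manifold with the same properties.
\end{proof}

If $K$ is slice in a homotopy $4$-ball, Theorem \ref{thm:ball} and \cite{Sch} show that $s^{\F_p}(K)=0$ for all but finitely many primes $p$. We used characteristic $0$ for the exponential map in Proposition \ref{prp:torus}, for the vanishing theorems, and for the representations of $S_n$. We do not know how to avoid it, but we expect the result to hold integrally.

\begin{conjecture}
If $K$ is slice in a homotopy $4$-ball, then $s^\Z(K)=0$, and $s^\F(K)=0$ for every field $\F$.
\end{conjecture}

Simple connectivity is needed for Wall's theorems. Our argument therefore leaves open whether $s$ vanishes on all knots which are slice in an integral or rational homology ball.

\end{document}
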